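# Realizing all reduced free homotopy classes in the planar three-body problem: arbitrary masses, and zero angular momentum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Moeckel and Montgomery proved that every reduced free homotopy class of the planar Newtonian three-body problem is realized by a reduced periodic solution, if the masses are nearly equal and the angular momentum is small and nonzero. We remove the hypothesis on the masses. We also prove that, for an open set of masses, every class is realized at zero angular momentum.

## 1. Results

Three masses $m_1\ge m_2\ge m_3>0$ move in the plane under Newtonian gravity, with energy $h<0$ and angular momentum $\mu$. Modulo translations and rotations, the collision-free configuration space is homotopy equivalent to $S^\circ$, the shape sphere minus the binary collision points $B_{12},B_{13},B_{23}$. A *reduced periodic solution* is a collision-free solution that is periodic modulo rotation. It *realizes* a free homotopy class of loops in $S^\circ$, and hence a reduced syzygy sequence.

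**Previous results.** The best result I know is that of Moeckel and Montgomery [MM]: for equal or nearly equal masses and small $\mu\ne0$, every class is realized. The original question, due to Hsiang and Montgomery, concerns $\mu=0$; see [MM, Question 1] and [ACS, Problem 4]. To my knowledge it has not been answered for any masses, although it is understood for strong-force potentials [Mon]. Symbolic dynamics is known for much more general masses [Moe89, GMPS], but those results do not realize all classes.

**Theorem A.** *For any positive masses and any $h<0$ there is $\mu_0>0$ such that, for every $\mu$ with $0<|\mu|<\mu_0$, every free homotopy class of $S^\circ$ is realized by a reduced periodic solution of energy $h$ and angular momentum $\mu$.*

**Theorem B.** *For every compact $K\subset(1,\infty)$ there is $\varepsilon_0>0$ with the following property. If $m_2/m_3\in K$ and $m_2<\varepsilon_0m_1$, then the conclusion of Theorem A holds for all $|\mu|<\mu_0$, including $\mu=0$.*

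The case of equal masses with $\mu=0$ is not settled here. Proposition 10 gives a sufficient condition, valid for any masses, in terms of a single connecting orbit.

**Method.** The proof in [MM] uses all three isosceles subproblems, which forces nearly equal masses. We use only one collinear subproblem. It contains two ejection–collision orbits with exactly one binary collision each. Missing these collisions on a prescribed side produces two generators of $\pi_1(S^\circ)$ and their inverses. At $\mu=0$ we replace the spin of the triangle near triple collision by an excursion that stops and retraces its path.

The general scheme of spiralling at an Euler rest point, the spin connection and topological gluing is Moeckel's [Moe83, Moe89]. Cycles of rest points at $\mu=0$ appear in his work on the isosceles problem [Moe84]. We use as standard facts Levi-Civita regularization, analyticity of local invariant manifolds, and the convergence of triple collision orbits to rest points of McGehee's flow [McG].

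## 2. Preliminaries

By scaling, take $h=-1$. Let $r^2$ be the moment of inertia, $s$ the shape, on a round sphere of radius $1/2$, and $-U(s)/r$ the potential. Primes denote derivatives in McGehee's time $d\tau=r^{-3/2}dt$. With $v=r'/r$ and $\omega=\mu/\sqrt r$, the reduced equations are

$$
\begin{gathered}
r'=vr,\qquad \omega'=-\tfrac12v\omega,\qquad v'=\tfrac12v^2+|s'|^2+\omega^2-U,\\
s''=\nabla U-\tfrac12vs'-2\omega Js',\qquad v^2+|s'|^2+\omega^2=2U-2r .
\end{gathered}\tag{1}
$$

Here $s''$ is the covariant derivative and $J$ is rotation by a right angle. We treat $r\ge0$ and $\omega$ as independent variables.

The *collision manifold* $\mathcal C=\{r=\omega=0\}$ describes the solutions with zero energy and zero angular momentum, modulo scaling. On it,
$$v'=\tfrac12|s'|^2,\qquad v^2\le 2U.$$
Let $\sigma$ be reflection of the plane and $R$ time reversal. Each changes the sign of $\mu$.

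Let $L$ and $\sigma L$ be the equilateral shapes. Let $E$ be the Euler central configuration with body 2 in the middle; it lies on the equatorial arc from $B_{12}$ to $B_{23}$. The group $\pi_1(S^\circ,E)$ is free on loops $A_{12},A_{23}$, where $A_{ij}$ runs along this arc, once around $B_{ij}$, and back. The reflection $\sigma$ inverts each $A_{ij}$.

For $P\in\{L,E\}$, we also write $P$ for the rest point in $\mathcal C$ with shape $P$ and $v=v_P=\sqrt{2U(P)}$. Put $P^*=RP$. Near $P$ use coordinates $z=(s-P,s')\in\mathbb R^4$ and the time $d\rho=v\,d\tau$. Then

$$
\frac{dz}{d\rho}=\mathcal Az+f(z,r,\omega),\qquad \frac{dr}{d\rho}=r,\qquad \frac{d\omega}{d\rho}=-\frac\omega2, \tag{2}
$$

where $f$ is analytic, $f(0,r,\omega)=0$ and $D_zf(0,0,0)=0$. Each eigenvalue $\kappa$ of $\operatorname{Hess}U(P)/U(P)$ gives two eigenvalues of $\mathcal A$:

$$
-\tfrac14\pm\sqrt{\tfrac1{16}+\tfrac\kappa2}. \tag{3}
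$$

The values of $\kappa$ are classical [SM]. At $L$ they are

$$
\kappa_\pm=\tfrac12\big(3\pm\sqrt{9-\beta}\big)>0,\qquad \beta=\frac{27(m_1m_2+m_1m_3+m_2m_3)}{(m_1+m_2+m_3)^2}. \tag{4}
$$

At $E$, the eigenvalue along the equator is positive. If the mutual distances are $r_{12}=x$, $r_{23}=y$ and $r_{13}=1$, the normal eigenvalue is $-\nu$, where

$$
\nu=\frac{m_1(1+x^{-1}+x^{-2})+m_3(1+y^{-1}+y^{-2})}{\lambda_E},\qquad \lambda_E=m_1+m_3+m_2(x^{-2}+y^{-2}).
$$

**Lemma 1.** *For all masses $\nu>1/5$. Hence the normal eigenvalues of $\mathcal A$ at $E$ are $\Lambda=-\frac14+i\vartheta$ and $\bar\Lambda$, with $\vartheta>0$.*

*Proof.* The central configuration equation is

$$
\lambda_Ey=(m_2+m_3)y^{-2}+m_1(1-x^{-2}). \tag{5}
$$

It rearranges to $m_2xy^{-2}+m_3(y^{-2}-y)=m_1(x^{-2}-x)+m_2yx^{-2}$. So $m_2xy^{-2}\le2m_1x^{-2}$. This gives $m_2y^{-2}\le4m_1x^{-2}$ if $x\ge1/2$, and the same bound is trivial if $x\le1/2$. Therefore $\lambda_E\le m_1+m_3+5m_1x^{-2}$, and $\nu>1/5>1/8$. ∎

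Split $z=(z_s,z_u)$ into stable and unstable parts, with adapted norms. The dimension of $z_u$ is $2$ at $L$ and $1$ at $E$. The next lemma is Shilnikov's boundary value problem.

**Lemma 2.** *There are small $\delta,c>0$ with the following property. For $T>0$, $|a|,|b|,|\omega_0|\le\delta$ and $0\le r_1\le\delta$, system (2) has a unique small solution on $[0,T]$ with*
$$z_s(0)=a,\qquad z_u(T)=b,\qquad \omega(0)=\omega_0,\qquad r(T)=r_1.$$
*It depends continuously on the data, and*

$$
|z(\rho)|\le2|a|e^{-c\rho}+2|b|e^{-c(T-\rho)}. \tag{6}
$$

*As $T\to\infty$, we have $z(0)\to Z^s(a,\omega_0)$ and $z(T)\to Z^u(b,r_1)$ uniformly. Here $Z^s$ and $Z^u$ parametrize the local stable manifold, in $\{r=0\}$, and the local unstable manifold, in $\{\omega=0\}$.*

*Proof.* Write the variation of constants formula forward for $z_s$ and backward for $z_u$. Since $f$ vanishes at $z=0$ and has small Lipschitz constant, this defines a contraction that preserves (6). Any limit of these solutions as $T\to\infty$, seen from either end, is a small solution on a half-line. Such a solution is determined by its data. ∎

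We call a continuous map from a box in $\mathbb R^k$ to $\mathbb R^k$ *essential* if it has no zero on the boundary and has nonzero Brouwer degree.

## 3. Three collinear orbits

We use three cross-sections, each with coordinates $(e,n)\in\mathbb R^2\times\mathbb R^2$ and defined for all small $\mu$.

* $\Sigma_0$ is $\{v=0\}$, near the point where the homothetic solution of shape $E$ has maximal size. Let $\chi$ be arclength along the equator from $E$, and $\chi_\perp$ the signed distance from the equator. Put $e=(\chi,\chi')$ and $n=(\chi_\perp',\chi_\perp)$.
* For $ij=12$ or $23$, let $X=q_j-q_i$, and let $Y$ join the centre of mass of this pair to the third body. Regularize by $X=\pm u^2Y/|Y|$ and $dt=|X|\,d\hat t$. Choose the sign so that $u=u_1+iu_2$ is real on the arc containing $E$. Then $\Sigma_{ij}$ is $\{u_1=0\}$ near $u=0$, with $e=(|Y|,\frac d{dt}|Y|)$ and $n=(u_2,du_2/d\hat t)$. We fix the sign of $u$ by requiring $du_1/d\hat t<0$.

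In each section, at $\mu=0$, the collinear states form the set $\{n=0\}$. With $\bar e=(e_1,-e_2)$,

$$
\sigma(e,n)=(e,-n),\qquad R(e,n)=(\bar e,-n_1,n_2). \tag{7}
$$

A point of $\Sigma_{ij}$ is a collision exactly when $n_1=0$.

The manifold $W^u(E)$ is two-dimensional and consists of collinear orbits.

**Lemma 3.** *For each of the three sections, some orbit in $W^u(E)$ reaches it, with no earlier binary collision, and has the following property. Parametrize the neighbouring orbits of $W^u(E)$ by $p$ near $p_0$, and let $(e(p),0)$ be their intersections with the section. Then $(p_0,p_0)$ is an isolated zero of $e(p)-\bar e(\tilde p)$, of local degree $\pm1$.*

*Proof.* Collinear orbits satisfy $\chi''+\frac12v\chi'=U_\chi$, where $\chi U_\chi>0$ for $\chi\ne0$. Hence $e^{\int v/2}\chi\chi'$ is nondecreasing. On a nonhomothetic orbit of $W^u(E)$ it tends to $0$ in the past, so $\chi\chi'>0$ up to the first binary collision.

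The same argument applies to the linearization along the homothetic orbit. Thus both components of $de/dp$ are nonzero there, and $e$ is transverse to $\bar e$. This settles $\Sigma_0$.

For the other sections we use the following fact.

> $(*)$ If a collinear orbit of (1) has $\chi\chi'>0$ at some time, then $|\chi|$ increases until a binary collision occurs.

Indeed, $|v|\le\sqrt{2U}$, and $|U_\chi|/\sqrt U$ is bounded below away from $E$. So $|\chi'|$ stays bounded below. The change in $\log r$ is finite because $\sqrt U$ is integrable in $\chi$.

Parametrize analytically, by $p\in[0,1)$, the orbits of $W^u(E)$ that move toward $B_{ij}$. Let $p=0$ be the orbit in $\mathcal C$, and let $p\to1$ approach the homothetic orbit. By $(*)$, their first collisions define an analytic immersed curve $e(p)$, $0<p<1$.

At a collision, $e_2$ has the sign of $v$, so $e_2>0$ for small $p$. For $p$ near $1$, the length $|Y|$ starts to decrease before the collision. It is concave in $t$, so $e_2<0$. Hence $e_2$ changes sign at an isolated zero $p_0$.

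Let $\mathcal P\subset(0,1)$ be the closed set of parameters whose regularized orbit has no second binary collision. We claim that $\mathcal P$ is discrete.

On such an orbit $\ddot r_{13}\le-c<0$, because negative energy bounds the smallest distance. So the orbit ends in triple collision and converges to $E^*$. A nearby orbit either enters the analytic surface $W^s_{\rm loc}(E^*)$, or leaves $E^*$ with $\chi\chi'>0$ and collides again. Thus $\mathcal P$ is locally the zero set of an analytic function. It is therefore discrete or equal to $(0,1)$.

The orbit $p=0$ has increasing $v>v_E$, so it stays away from the shape $E$. After its first collision, $|\chi|''\ge|U_\chi|\ge c>0$ as long as $|\chi|$ is not increasing. By $(*)$ it collides again, and so do the orbits with small $p$. This proves the claim.

If $e(p)=\bar e(\tilde p)$, then $p,\tilde p\in\mathcal P$ by reversibility. So the zero $(p_0,p_0)$ is isolated. It remains to see that the curves cross.

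If $de_1/dp\ne0$ at $p_0$, they are graphs $e_2=\pm k(e_1)$, and $k$ changes sign. Otherwise they are graphs $e_1=k(\pm e_2)$, whose difference is odd and has an isolated zero. In both cases the degree is $\pm1$. ∎

Fix $r_1>0$ so small that these three orbits pass through points $Z^u(x_0,r_1)$ with $|x_0|<\delta$. From now on we use the coordinate $x$ in $Z^u(x,r_1)$ in place of $p$.

## 4. Collision-free connections to $E$

Near $E$ in $\mathcal C$, the analytic function $g(z)=z_u-Z^s(z_s,0)_u$ vanishes exactly on the local stable manifold.

**Definition.** An arc $c:[-1,1]\to\mathcal C$ is a *crossing arc* if, for some $\tau_0$:

* it flows without collision for time $\tau_0$ to an arc $\hat c$ in the neighbourhood $|z|<\delta$ of $E$;
* $g(\hat c(\theta))$ has the sign of $\theta$;
* the orbit of $c(0)$ is not collinear.

We find crossing arcs by Ważewski's method.

### A region with outward force

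Take a pair with $m_i\ge m_j$, its Jacobi vectors $X,Y$ as above, and the third body $k$. The angle $\psi_{ij}$ from $X$ to $Y$ is the longitude about the axis through $B_{ij}$. Its level curves are therefore geodesics.

At $\mu=0$, the derivative $\dot\psi_{ij}$ is a negative multiple of $X\wedge\dot X$. Newton's equations give

$$
\tfrac d{dt}(X\wedge\dot X)=m_k(X\wedge Y)(r_{jk}^{-3}-r_{ik}^{-3}).
$$

So, when $0<\psi_{ij}<\pi$ and $\dot\psi_{ij}=0$, the acceleration $\ddot\psi_{ij}$ is a positive multiple of $r_{jk}-r_{ik}$.

Put $d=(m_i-m_j)/(m_i+m_j)$ and $l=|X|/|Y|$. Then $r_{ik}^2-r_{jk}^2=2X\cdot Y-d|X|^2$. At $L$ this gives $\cos\psi_{ij}^L=d\,l_L/2$. Hence, on the meridian through $L$,

$$
r_{ik}^2-r_{jk}^2=d\,|X||Y|\,(l_L-l). \tag{8}
$$

Suppose $m_1>m_3$. Let $C$ be the antipode of $B_{13}$, the shape with body 2 at the centre of mass of the other two. At $C$, body 2 is pulled toward body 1. So $\nabla U(C)$ points toward $B_{12}$, and $E$ lies between $C$ and $B_{23}$.

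Let $\Omega\ni E$ be the open geodesic quadrilateral with vertices $L,B_{23},\sigma L,C$. Let $\Gamma_B$ be the union of the two sides through $B_{23}$, and $\Gamma_C$ the union of the two through $C$.

* On the side $LB_{23}$ we have $l<l_L$, and $\Omega$ lies on the side $\psi_{23}>\psi_{23}^L$. If $m_2>m_3$, then (8) gives $\ddot\psi_{23}<0$ for tangent orbits. If $m_2=m_3$, tangent orbits are isosceles and remain on the same great circle.
* On the side $LC$ we have $l>l_L$, and $\Omega$ lies on the side $\psi_{13}<\psi_{13}^L$. By (8), tangent orbits have $\ddot\psi_{13}>0$.

Thus each side either has strictly outward force or is invariant. The interior angle at $C$ is $2\psi^L_{13}<\pi$, and the angle at $B_{23}$ is less than $2\pi$.

If all masses are equal, take $C=B_{12}$ instead. All four sides are then invariant, and $\Gamma_C$ is treated below exactly like $\Gamma_B$.

### Exit types

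Let $\mathcal N\subset\mathcal C$ be the set $\{s\in\Omega,\ v>v_L\}$. Fix $V>v_E$ so large that $\bar\Omega\cap\{2U\ge V^2\}$ lies in a small neighbourhood of $B_{23}$. A state in $\mathcal N$ has

* *type B* if its forward orbit reaches $\Gamma_B$, possibly at a collision, or reaches $v>V$, before reaching $\Gamma_C$;
* *type C* if it reaches $\Gamma_C$ first;
* *type 0* otherwise.

**Lemma 4.** *Suppose that an analytic arc of noncollinear orbits in $\mathcal C$ flows without collision, in a time depending continuously on the parameter, to a path in $\mathcal N$. If this path contains both types B and C, then a suitably parametrized subarc is a crossing arc.*

*Proof. Types B and C are open.* The condition $v>V$ is open, so consider a first meeting with $\partial\Omega$. It is not at $L$ or $\sigma L$, since $v_L^2<v^2\le2U$.

At an interior point of a side, the orbit crosses transversally. Indeed, a tangent orbit would not have been in $\Omega$ just before. At $C$ the velocity is nonzero for the same reason. Since the angle there is less than $\pi$, the orbit leaves $\bar\Omega$ at once.

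If the orbit collides at $B_{23}$, Levi-Civita regularization shows that nearby orbits either collide or turn through nearly $2\pi$ about $B_{23}$. In every case, nearby orbits leave $\Omega$ near the same point.

*Orbits of type 0 converge to $E$.* Such an orbit has $v\le V$. In a sufficiently small disc about $B_{23}$ we then have $|s'|\ge2$, so $v'\ge\max(2,|s'|)$. The orbit therefore spends finite time and finite arclength in that disc. Since it does not collide, it stays in a compact collision-free set. As $v'=\frac12|s'|^2$, LaSalle's principle shows that it converges to a rest point, and this must be $E$.

*Conclusion.* Near a parameter of type 0, take $\tau_0$ large. Parameters with $g(\hat c(\theta))=0$ have type 0. The other orbits follow one of the two branches of $W^u(E)\cap\mathcal C$, according to the sign of $g$. By $(*)$, these branches have types B and C. By openness, the two signs of $g$ correspond to the two types.

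So the parameters of type 0 form a closed proper subset that is locally the zero set of an analytic function. This set is finite. At one of its points the type changes, and there $g$ changes sign. ∎

**Proposition 5.** *For all masses, $W^u_{\rm loc}(L)\cap\mathcal C$ contains crossing arcs arbitrarily close to $L$.*

*Proof.* This manifold is a graph over the shape, and $v>v_L$ on it away from $L$. The positive eigenvalue in (3) increases with $\kappa$. Hence, in normal coordinates, the graph has the form

$$
s'=c_1(s-L)+c_2\nabla U(s)+O(|s-L|^2),\qquad c_2>0.
$$

Lift to it a small circular arc about $L$ that crosses $\Omega$ from $\Gamma_B$ to $\Gamma_C$.

On a side with $d>0$, the outward component of $\nabla U$ is at least a positive multiple of $|s-L|$, by (8). So the velocity at that endpoint points strictly outward.

On a side with $d=0$, the orbit of the endpoint stays on the side, by symmetry. It cannot converge to a rest point. By the preceding proof, it collides or reaches $v>V$.

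In either case, nearby points of the arc have the type of that side. Apply Lemma 4. ∎

## 5. Matching two spirals

A *source* is a continuous family of states $c(\theta,\lambda,\xi)$ with $\mu=0$ and $r=\lambda>0$, which converges uniformly to a crossing arc $c(\theta)$ as $\lambda\to0$. Here $\xi$ ranges over a compact set.

Fix a source, one of the three sections $\Sigma$, and the corresponding $x_0$. For a large integer $j$ put
$$\lambda_j=e^{-2\pi j/\vartheta},\qquad \lambda=\lambda_je^{-t}.$$
To $(\theta,x,t)$, with $x$ near $x_0$ and $t$ bounded, we attach a *half-orbit*:

1. Follow $c(\theta,\lambda,\xi)$ for time $\tau_0$, to a state $(\hat r,\hat z)$ near $E$.
2. Take the solution of Lemma 2 at $E$ that runs from $r=\hat r$ to $r=r_1$, with $a=\hat z_s$ and $b=x$.
3. Continue it to the point $(e,n)\in\Sigma$.

This is a true orbit when the gap $g_j=\hat z_u-z_u(0)$ vanishes. We claim that, uniformly as $j\to\infty$,

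$$
g_j\to g(\hat c(\theta)),\qquad e\to e(x),\qquad \lambda_j^{-1/4}n\to Q(x)\,e^{\Lambda t}\,n_0(\theta). \tag{9}
$$

Here $Q(x)\in GL_2(\mathbb R)$ and $n_0(\theta)\in\mathbb C=\mathbb R^2$ are continuous, and $n_0(0)\ne0$.

The first two limits follow from Lemma 2. For the third, $\sigma$-symmetry shows that the normal part $z_\perp$ of $z$ satisfies

$$
dz_\perp/d\rho=(\Lambda+N(z,r))\,z_\perp ,
$$

where $N$ is a real $2\times2$ matrix with $N(0,0)=0$. By (6), $\|N\|=O(e^{-c\rho}+e^{-c(T-\rho)})$.

Conjugation by the conformal map $e^{\Lambda\rho}$ preserves norms. So dominated convergence on $[0,T/2]$ and on $[T/2,T]$ shows that the fundamental matrix is
$$(Q_++o(1))\,e^{\Lambda T}\,(Q_-+o(1)).$$
The matrices $Q_\pm$ are invertible and depend continuously on the limiting orbits in $W^u(E)$ and $W^s(E)$.

Next, $T=2\pi j/\vartheta+t+\log(r_1\lambda/\hat r)$, and $\lambda/\hat r$ converges to a positive function of $\theta$. The map in step 3 is a $\sigma$-equivariant local diffeomorphism, so it contributes one more invertible matrix. Finally, $\hat c(0)$ has nonzero normal part because its orbit is not collinear. This proves (9).

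Let $\varrho$ be $R$ or $\sigma R$. By (7), it acts on the $n$-plane as a reflection. Let $\Pi$ be either open half-plane bounded by the line on which $\varrho=-1$. Take two half-orbits, the second marked with tildes, and put

$$
\Phi=\big(g_j,\ \tilde g_j,\ (e,n)-\varrho(\tilde e,\tilde n)\big)\in\mathbb R^6 .
$$

At a zero of $\Phi$, the first half-orbit and the reversed $\varrho$-image of the second join to form one regularized orbit.

**Proposition 6.** *There is a box of parameters $(\theta,x,t,\tilde\theta,\tilde x,\tilde t)$ on which $\Phi$ is essential for all large $j$ and all $\xi,\tilde\xi$. At every zero, $n\in\Pi$.*

*Proof.* Let $n(t)=Q(x_0)e^{\Lambda t}n_0(0)$. Choose an interval $I=[t_0,t_0+\pi/\vartheta]$ during which this spiral crosses $\Pi$.

In a linear coordinate on $\partial\Pi$, the arc $n(I)$ has endpoints $1$ and $-k$, where $k=e^{-\pi/(4\vartheta)}<1$. Its mirror image also lies in $\bar\Pi$, and has endpoints $-1$ and $k$. These two pairs interlace. So $n(t)-\varrho n(\tilde t)$ has degree $\pm1$ on $I\times I$. Shrink $I$ slightly, keeping the degree, so that $n(I)\subset\Pi$.

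Rescale the last two components of $\Phi$ and pass to the limit (9). Take a small box in $(\theta,x,\tilde\theta,\tilde x)$ about $(0,x_0,0,x_0)$. The first four components of the limit do not involve $t,\tilde t$. By Lemma 3 and the definition of a crossing arc, they vanish only at the centre, with degree $\pm1$.

We may therefore freeze these four variables in the last two components without changing the degree. The result is a product of two maps of degree $\pm1$. Uniform convergence gives both assertions. ∎

## 6. Periodic orbits and the proof of Theorem A

In this section $Z^s$ and $Z^u$ refer to $L$, and $\mathbb D=\{\xi\in\mathbb R^2:|\xi|\le\delta\}$. Homotopies of shape paths may move endpoints within small discs about $L$ and $\sigma L$.

### Links

By Proposition 5, there is a crossing arc $Z^u(\xi_0(\theta),0)$ with $|\xi_0|\le\delta/2$. Let $\gamma$ be the shape path, from $L$ to $E$, of its central orbit. Use the source $Z^u(\xi_0(\theta),\lambda)$ and $\varrho=\sigma R$. Then $\Pi=\{n_1>0\}$ or $\Pi=\{n_1<0\}$.

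Apply Proposition 6 once to $\Sigma_0$, and twice to each $\Sigma_{ij}$, with the two choices of $\Pi$. Fix one large $j$.

Every zero gives a collision-free orbit, since a collision could occur only on $\Sigma_{ij}$, where $n_1\ne0$. There $u$ crosses the imaginary axis once, at $in_1$. So $u^2$ winds once about $0$, in a direction determined by the sign of $n_1$. The five cases thus give shape paths homotopic to

$$
\gamma\,w\,(\sigma\gamma)^{-1},\qquad w\in\{1,\ A_{12}^{\pm1},\ A_{23}^{\pm1}\}. \tag{10}
$$

Write $P_w$ and $\Phi_w$ for the corresponding boxes and maps.

Choose $r_*>0$ smaller than all the values of $\lambda$ used, and put $Z(\xi)=Z^u(\xi,r_*)$. Given the angular momentum, we identify an expanding state at $r=r_*$ near $L$ with its coordinate $z\in\mathbb R^4$.

For $p\in P_w$, the two half-orbits extend backward to states $Z(\xi(p))$ and $Z(\tilde\xi(p))$, where $\xi,\tilde\xi:P_w\to\mathbb D$ are continuous. Now start instead from nearby states $z,\tilde z$ with angular momentum $\mu$. Follow them to $r=\lambda$ and $r=\tilde\lambda$, and repeat steps 1–3. This defines a continuous map $\Phi_w(p;z,\tilde z,\mu)$.

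By compactness there is $\eta>0$ such that, whenever

$$
|z-Z(\xi(p))|\le\eta,\qquad|\tilde z-Z(\tilde\xi(p))|\le\eta,\qquad|\mu|\le\eta ,
$$

the following hold.

* **(L1)** $\Phi_w\ne0$ for $p\in\partial P_w$.
* **(L2)** If $\Phi_w=0$, the orbit of $z$ reaches $\sigma R\tilde z$ without collision, and its shape path is homotopic to (10).

We call these orbit segments *links*.

### Returns

**Definition.** A *return* at angular momentum $\mu$ consists of a box $P$ and continuous maps $\Psi,z,\tilde z$ of $(q,\xi,\tilde\xi)\in P\times\mathbb D^2$ such that:

* $|z-Z(\xi)|\le\eta$ and $|\tilde z-Z(\tilde\xi)|\le\eta$;
* $\Psi(\cdot,\xi,\tilde\xi)$ is essential for all $\xi,\tilde\xi$;
* if $\Psi=0$, a collision-free orbit of angular momentum $\mu$ runs from $R\tilde z$ to $z$, with null-homotopic shape path.

**Proposition 7.** *If $|\mu|\le\eta$ and returns exist at $\mu$ and $-\mu$, then every class is realized at angular momentum $\mu$.*

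*Proof.* Write the class as a word $w_1\cdots w_{2m}$ in the five letters of (10). The letter $1$ allows us to make the length even and positive. Put
$$\epsilon_i=(-1)^{i-1},\qquad \mu_i=\epsilon_i\mu,\qquad \hat w_i=w_i^{\epsilon_i},$$
with indices modulo $2m$.

Take unknowns $p_i\in P_{\hat w_i}$, and $q_i$ in the box of the return at $\mu_i$. Evaluate that return at $(q_i,\xi(p_i),\tilde\xi(p_{i-1}))$, and call its values $\Psi_i,z_i,\tilde z_{i-1}$. Consider the system

$$
\Psi_i=0,\qquad\Phi_{\hat w_i}(p_i;z_i,\tilde z_i,\mu_i)=0\qquad(1\le i\le2m).
$$

First deform $(z_i,\tilde z_i,\mu_i)$ linearly to $(Z(\xi(p_i)),Z(\tilde\xi(p_i)),0)$ in the second group of equations. Then deform the arguments $\xi,\tilde\xi$ of each $\Psi_i$ to $0$. By (L1) and the definition of a return, no zero meets the boundary of the product box. The final map is a product of essential maps. So the original system has a solution.

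The $i$-th return and link together form an orbit from $R\tilde z_{i-1}$ to $\sigma R\tilde z_i$, with angular momentum $\mu_i$. Apply $\sigma^{i-1}$ to it. The resulting pieces all have angular momentum $\mu$, and they join into a closed collision-free orbit. By (L2), its shape path is homotopic to $\gamma\,w_1\cdots w_{2m}\,\gamma^{-1}$. ∎

### Returns with spin

In $\{r=0\}$ there are two orbits from $L^*$ to $L$ with $s\equiv L$, one for each sign of $\omega$. These are the spin connections of [Moe89]. We give a direct proof of their transversality.

**Lemma 8.** *For all masses, $W^u(L^*)$ and $W^s(L)$ meet transversally in $\{r=0\}$ along these orbits.*

*Proof.* By reversibility, assume $\omega>0$. With $\alpha'=\omega$, the orbit is $v=v_L\sin\frac\alpha2$, $\omega=v_L\cos\frac\alpha2$, for $|\alpha|<\pi$. A shape variation $\mathbf x=(x,y)$ satisfies

$$
\mathbf x_{\alpha\alpha}+2J\mathbf x_\alpha=\frac{D\mathbf x}{1+\cos\alpha},\qquad D=\operatorname{diag}(\kappa_+,\kappa_-).
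$$

We must show that a solution decaying at both ends is zero. The stable eigenvalues in (3) are less than $-\frac12$. So such a solution satisfies $|\mathbf x|+|\mathbf x'|=O(\omega^{1+c})$ for some $c>0$, and all boundary terms below vanish. Integration by parts gives

$$
0=Q_D(x,y):=\int_{-\pi}^{\pi}\Big(|\mathbf x_\alpha|^2+2(xy_\alpha-yx_\alpha)+\frac{\mathbf x\cdot D\mathbf x}{1+\cos\alpha}\Big)d\alpha .
$$

Let $Q_0$ be this form for $D=\operatorname{diag}(3,0)$, and put $T=\tan\frac\alpha2$. Using $T_\alpha=\frac12(1+T^2)=(1+\cos\alpha)^{-1}$, another integration by parts gives

$$
Q_0(x,y)=\int_{-\pi}^{\pi}\Big[\Big(x_\alpha+\frac{3Tx-y}2\Big)^2+\Big(y_\alpha+\frac{3x+Ty}2\Big)^2\Big]d\alpha .
$$

Since $\kappa_++\kappa_-=3$, we have $3Q_D(x,y)=\kappa_+Q_0(x,y)+\kappa_-Q_0(y,-x)$. So all four squares vanish. Eliminating the derivatives gives $y=-Tx$ and $x=Ty$. Hence $\mathbf x=0$. ∎

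**Proposition 9.** *Returns exist for all small $\mu\ne0$.*

*Proof.* Apply Lemma 2 at $L$, from $r=\mu^2/\delta^2$ to $r=r_*$, with small $a$, with $b=\xi$, and with $\omega_0=\delta\operatorname{sgn}\mu$. Let $z$ be the final state. Follow the initial state backward, near the spin connection, to a point $o\in\{v=0\}$.

Construct $\tilde z$ and $\tilde o$ in the same way from $(\tilde a,\tilde\xi,-\mu)$. Put $q=(a,\tilde a)$ and $\Psi=o-R\tilde o$, computed in the coordinates $(s,s')$ of the section.

As $\mu\to0$, we have $z\to Z(\xi)$ and $\tilde z\to Z(\tilde\xi)$ uniformly. Also, $\Psi$ converges uniformly to the difference of parametrizations of $W^s(L)$ and $W^u(L^*)$ in the section. By Lemma 8, this limit has a nondegenerate zero at $q=0$. So $\Psi$ is essential on a fixed small box. The shape stays near $L$ throughout. ∎

Propositions 7 and 9 prove **Theorem A**.

### Returns without spin

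**Proposition 10.** *Suppose that $W^u_{\rm loc}(L^*)\cap\mathcal C$ contains a crossing arc. Then returns exist, and so every class is realized, for all small $|\mu|$, including $\mu=0$.*

*Proof.* Write the arc as $RZ^s(a(\theta),0)$. Apply Lemma 2 at $L$, from $r=\lambda$ to $r=r_*$, with $a=a(\theta)$, $b=\xi$ and $\omega_0=0$. Then $c(\theta,\lambda,\xi)=Rz(0)$ is a source. Its orbit comes from $Rz(T)$, and $z(T)\to Z(\xi)$ uniformly as $\lambda\to0$.

Apply Proposition 6 to this source, with $\Sigma_0$ and $\varrho=R$, and let $\Psi=\Phi$. Assign $\tilde\xi$ to the first half-orbit and $\xi$ to the second. Let $\tilde z$ and $z$ be their states $z(T)$. Fix $j$ so large that these are within $\eta/2$ of $Z(\tilde\xi)$ and $Z(\xi)$.

A zero gives a collision-free orbit from $R\tilde z$ to $z$. Its shape follows the connection from $L^*$ to $E$, stays near $E$, and then follows the same path backward. It is therefore null-homotopic. This is a return at $\mu=0$. With $j$ fixed, the construction depends continuously on $\mu$, so it gives returns for all small $|\mu|$. ∎

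## 7. Proof of Theorem B

We verify the hypothesis of Proposition 10 for the masses $(1,\varepsilon k_2,\varepsilon k_3)$, where $k_2>k_3$ and $\varepsilon$ is small.

Use heliocentric positions $x_j=q_j-q_1\in\mathbb C$ and momenta $\varepsilon p_j$. After division by $\varepsilon$, the Hamiltonian is

$$
H_2+H_3-\varepsilon k_2k_3F,\qquad H_j=\frac{(1+\varepsilon k_j)|p_j|^2}{2k_j}-\frac{k_j}{|x_j|},\qquad F=\frac1{|x_3-x_2|}-\frac{p_2\cdot p_3}{k_2k_3}.
$$

Use $\zeta=x_3/x_2$ as shape coordinate, with $L=e^{i\pi/3}$. Replace $r$ by $r/\sqrt\varepsilon$; this rescales $\tau$, $v$ and $U$ by constants. The flow on $\mathcal C$ then depends smoothly on $\varepsilon\ge0$, away from collisions.

### 7.1. A Melnikov function

At $\varepsilon=0$, consider the pairs of Kepler parabolas

$$
\begin{aligned}
x_2&=\tfrac12(\sigma_2+iq)^2, & t&=\tfrac16\sigma_2^3+\tfrac12q^2\sigma_2,\\
x_3&=\tfrac12e^{i\pi/3}(\sigma_3-ip)^2, & t+\Delta&=\tfrac16\sigma_3^3+\tfrac12p^2\sigma_3,
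\end{aligned}\tag{11}
$$

with real parameters $\sigma_j$, and with $p=G/k_3$, $q=G/k_2$, $G>0$. Their angular momenta are $G_2=-G$ and $G_3=G$. Their axes make the angle $\pi/3$.

The equation $x_2=x_3$ has exactly two solutions,
$$\sigma_3=\sqrt3p\pm2q,\qquad \sigma_2=\sqrt3q\pm2p.$$
So the two bodies collide for exactly two values $\Delta_\pm$ of the delay. Substitution gives

$$
\Delta_--\Delta_+=\tfrac83(p-q)^3>0 .
$$

For $\Delta_+<\Delta<\Delta_-$ define

$$
M(G,\Delta)=\int_{-\infty}^\infty F\,dt=\int_{-\infty}^\infty\Big(\frac1{|x_3-x_2|}-\dot x_2\cdot\dot x_3\Big)dt .
$$

To check convergence, put $S=(6t)^{1/3}$ and $\alpha=(p+q)/S$. Then $\sigma_j=S+O(1/S)$, and

$$
F=\frac2{S^2}\Big(\frac1{2\sin(\frac\pi6-\alpha)}-2\cos(\tfrac\pi3-\alpha)+O(S^{-2})\Big)=O(S^{-4}).
$$

Moreover, $F$ is analytic in $(1/S,G,\Delta)$ near $1/S=0$. So $M$ is analytic and may be differentiated under the integral sign. Scaling gives

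$$
M(\lambda G,\lambda^3\Delta)=\lambda M(G,\Delta). \tag{12}
$$

**Lemma 11.** *$M>0$ for $\Delta_+<\Delta<\Delta_-$.*

*Proof.* The curve $X=x_3-x_2$ has the same direction $e^{2\pi i/3}$ at $t=\pm\infty$. It therefore has an integer winding number about $0$.

This number is $0$ for large $|\Delta|$. Indeed, after rescaling, that limit is $G\to0$, and then $X=e^{i\pi/3}|x_3|-|x_2|$ is nonzero and stays in a sector.

At either collision, $\dot x_3=\pm e^{i\pi/6}\dot x_2$. So $(t,\Delta)\mapsto X$ is a local diffeomorphism there. Hence the winding number is $\pm1$ for $\Delta_+<\Delta<\Delta_-$.

We now use an action inequality in the spirit of Gordon [Gor]. Write $X=w^2/2$ with $w$ continuous, and put $e_0=e^{i\pi/3}$. Since the winding number is odd, we can choose $w$ so that $w=e_0S+\text{const}+o(1)$, with the same constant at both ends. Using $\frac12|\dot x_j|^2=\dot\sigma_j$, we obtain

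$$
\begin{aligned}
F&=\tfrac12|\dot X|^2+\frac1{|X|}-\dot\sigma_2-\dot\sigma_3\\
&=\frac{|w|^2}2\Big|\dot w-\frac{2e_0}{|w|^2}\Big|^2+\frac d{dt}\big(2\operatorname{Re}(\bar e_0w)-\sigma_2-\sigma_3\big).
\end{aligned}
$$

The total derivative integrates to zero, so $M\ge0$.

If $M=0$, then $X$ is itself a Kepler parabola, so $X/|X|^3=x_3/|x_3|^3-x_2/|x_2|^3$. For large $t$, the vectors $x_2,x_3$ are independent, and this forces $|X|=|x_2|=|x_3|$. But the angle between them is $\frac\pi3-2\alpha+O(S^{-2})\ne\frac\pi3$. ∎

Fix $G=1$. By Fatou's lemma, $M\to+\infty$ as $\Delta\to\Delta_\pm$. So $M$ has an interior minimum $\Delta_0$, and by analyticity $M_\Delta$ changes sign there. By (12) and Lemma 11,

$$
M_G(1,\Delta_0)=M(1,\Delta_0)>0. \tag{13}
$$

### 7.2. Coordinates near $L$

At $\varepsilon=0$, the potential is a function $U_0(|\zeta|)$ with a nondegenerate minimum at $|\zeta|=1$. So $\mathcal C$ contains a circle of rest points with $v>0$. Its normal eigenvalues are $v$, $-v/2$ and $-3v/2$, and its stable manifold is $\{rH_3=0\}$.

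Let $\varpi_j$ be the direction of the axis of the osculating conic of $H_j$, and put $\varphi=\varpi_3-\varpi_2$. The stable fibres at $\varepsilon=0$ are the level sets of $\varphi$.

We use Fenichel's theorem [Fen, Jon]. It says that a compact normally hyperbolic arc of rest points persists as a locally invariant curve, together with its stable and unstable manifolds and their invariant fibrations. All of these are $C^k$ in the phase variables and the parameter, for any given finite $k$.

Straightening these objects gives coordinates $(a,b,y)\in\mathbb R\times\mathbb R^2\times\mathbb R$ in which

$$
a'=\Lambda_ua,\qquad b'=\Lambda_sb,\qquad y'=\varepsilon\,m(y,\varepsilon)+O(|a||b|). \tag{14}
$$

The coefficients depend on all the variables; $\Lambda_u$ is uniformly positive and $\Lambda_s$ is uniformly contracting.

Put $L$ at the origin for every $\varepsilon$, so that $m(0,\varepsilon)=0$. At $\varepsilon=0$, arrange that $y=\varphi-\pi/3$ on $\{a=0\}$, and that $a=f_0\,rH_3$ with $f_0$ smooth and positive.

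By (3) and (4), the slow eigenvalue at $L$ is $\frac94(k_2+k_3)v_L\varepsilon+O(\varepsilon^2)$. Hence $m_y(0,0)>0$. We work in a box
$$|y|\le\delta_1,\qquad |a|,|b|\le\delta_2,$$
where $\delta_2\ll\delta_1\ll1$ are independent of $\varepsilon$.

For $\varepsilon>0$, the local unstable manifold of $L^*$ in $\mathcal C$ is $R\{a=y=0\}$. At $\varepsilon=0$, this set contains the incoming ends of the orbits (11). So, for $\Delta$ in a small interval $I$ about $\Delta_0$, these orbits continue smoothly to orbits in $W^u(L^*)$. After a fixed time they are in the box, having had no collision, with

$$
a=\varepsilon a_1(\Delta)+o(\varepsilon),\qquad y=\varepsilon y_1(\Delta)+o(\varepsilon).
$$

**Lemma 12.** *The function $a_1$ has the sign of $M_\Delta$, and $y_1(\Delta_0)=-k_2k_3M_G(1,\Delta_0)<0$.*

*Proof.* Let $\partial$ denote the $\varepsilon$-derivative at $\varepsilon=0$ along this family, at fixed $\tau$.

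Let $\tau_j$ be the time since pericentre on the osculating conic. The pairs $(\tau_j,H_j)$ and $(\varpi_j,G_j)$ are canonical Kepler elements. Hence

$$
\dot H_3=\varepsilon k_2k_3F_{\tau_3},\qquad\dot\varphi=-\varepsilon k_2k_3(F_{G_3}-F_{G_2}).
$$

As $\tau\to-\infty$, the orbits converge to $L^*$ together with their $\varepsilon$-derivatives. So $r\,\partial H_3$ stays bounded while $r\to\infty$, and thus $\partial H_3\to0$. Also $\partial\varphi\to\partial[\varphi(L^*)]$. This equals $\partial[\varphi(L)]$, because $\varphi\circ R=\varphi$. Integration now gives

$$
\partial H_3(+\infty)=k_2k_3M_\Delta,\qquad\partial\varphi(+\infty)-\partial[\varphi(L)]=-k_2k_3M_G. \tag{15}
$$

In the box, $(\partial a)'=\Lambda_u\partial a$. At $\varepsilon=0$, the function $H_3$ is conserved, so $\Lambda_u=(f_0r)'/(f_0r)$. Therefore $\partial a/(f_0r)$ is constant. Since $\partial a=f_0r\,\partial H_3+O(1)$, this constant is $k_2k_3M_\Delta$. This proves the first assertion.

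At $\Delta_0$ we get $\partial a\equiv0$. By (14), $\partial y$ is then constant, equal to $y_1(\Delta_0)$. As $\tau\to\infty$ we have $b\to0$, and so $\partial\varphi\to y_1(\Delta_0)+\partial[\varphi(L)]$. Now use (15) and (13). ∎

Shrink $I$ so that $y_1<0$ on $I$ and $a_1$ has opposite signs at its endpoints.

### 7.3. The crossing arc

Below, $c$ denotes positive constants independent of $\varepsilon$.

An orbit that spends time $T$ in the box satisfies $|a||b|\le\delta_2^2e^{-cT}$ throughout. By (14), one of our orbits can therefore reach $|y|=\delta_1$ only after a time $T\ge c/\varepsilon$. In that case the term $O(|a||b|)$ is exponentially small in $1/\varepsilon$. Since initially $y\le-c\varepsilon$, the coordinate $y$ is then strictly decreasing, with $y'\le -c\varepsilon|y|$.

It follows that every orbit leaves the box transversally, through $a=\pm\delta_2$ or through $y=-\delta_1$. The exit time depends continuously on $\Delta$.

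The two endpoints of $I$ leave in time $O(\log(1/\varepsilon))$, through the opposite faces $a=\pm\delta_2$. So some subinterval of $I$ flows to a path in the face $y=-\delta_1$ that joins $a=-\delta_2$ to $a=\delta_2$. On this path $|b|\le e^{-c/\varepsilon}$. We check that it satisfies the hypotheses of Lemma 4.

*Its shapes lie in $\Omega$.* They are within $O(\delta_2+\varepsilon)$ of $\zeta=e^{i(\pi/3-\delta_1)}$. In the $\zeta$-plane, the side $LB_{23}$ does not depend on $\varepsilon$. It joins $e^{i\pi/3}$ to $1$, and by (8) it runs strictly inside the unit disc, because $k_2>k_3$. The side $LC$ converges to the ray $\{\arg\zeta=\pi/3,\ |\zeta|\ge1\}$. So a fixed neighbourhood of $e^{i(\pi/3-\delta_1)}$ lies in $\Omega$.

*It satisfies $v>v_L$.* The backward orbit of $(a,0,-\delta_1)$ converges to $L$. While $y$ passes from $-\delta_1/4$ to $-\delta_1/2$, its shape moves a distance at least $c$ in time $O(1/\varepsilon)$. Since $v'=\frac12|s'|^2$, the Cauchy–Schwarz inequality gives $v\ge v_L+c\varepsilon$ at $(a,0,-\delta_1)$. An exponentially small change of $b$ leaves $v>v_L$.

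*Its endpoints have types B and C.* As $\varepsilon\to0$, the endpoints converge to the two ends of an unstable fibre of the circle of rest points. One end has $|\zeta|<1$, the other has $|\zeta|>1$, and both have $v^2>2U_0(1)$.

Choose $c_0>0$ so small that $2U_0(1\pm c_0)<v^2$ at both ends. Since $v$ increases and $v^2\le2U$, for small $\varepsilon$ neither forward orbit enters the annulus $1-c_0\le|\zeta|\le1+c_0$.

This annulus is a neighbourhood of $B_{23}$. It also contains $E$, since (5) gives $(r_{23}/r_{13})^3\le\varepsilon(k_2+k_3)$ there.

We have seen that $\Gamma_B\subset\{|\zeta|\le1\}$. Also $\Gamma_C\subset\{|\zeta|\ge1\}$, because $r_{12}/r_{13}$ decreases from $L$ to $C$ along the meridian $\psi_{13}=\psi_{13}^L<\pi/2$. Taking $V$ large, we conclude that the inner endpoint can only have type B, and the outer endpoint can only have type C.

Our orbits pass through an arc of the analytic manifold $W^u_{\rm loc}(L^*)\cap\mathcal C$, and this arc can be chosen analytic. By Lemma 4 it contains a crossing arc. Proposition 10 now applies.

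The sign conditions on $a_1$ and $y_1$ persist under small changes of $(k_2,k_3)$, so the bound on $\varepsilon$ is locally uniform. Compactness of $K$ completes the proof of **Theorem B**. ∎

## References

[ACS] A. Albouy, H. E. Cabral, A. A. Santos, Some problems on the classical $n$-body problem, *Celest. Mech. Dyn. Astron.* 113 (2012), 369–375.

[Fen] N. Fenichel, Geometric singular perturbation theory for ordinary differential equations, *J. Differential Equations* 31 (1979), 53–98.

[Gor] W. B. Gordon, A minimizing property of Keplerian orbits, *Amer. J. Math.* 99 (1977), 961–971.

[GMPS] M. Guardia, P. Martín, J. Paradela, T. M. Seara, Hyperbolic dynamics and oscillatory motions in the 3 body problem, arXiv:2207.14351.

[Jon] C. K. R. T. Jones, Geometric singular perturbation theory, in *Dynamical Systems*, Lecture Notes in Math. 1609, Springer, 1995, 44–118.

[McG] R. McGehee, Triple collision in the collinear three-body problem, *Invent. Math.* 27 (1974), 191–227.

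[MM] R. Moeckel, R. Montgomery, Realizing all reduced syzygy sequences in the planar three-body problem, *Nonlinearity* 28 (2015), 1919–1935. Preprint: Realizing all free homotopy classes for the Newtonian three-body problem, arXiv:1412.2263.

[Moe83] R. Moeckel, Orbits near triple collision in the three-body problem, *Indiana Univ. Math. J.* 32 (1983), 221–240.

[Moe84] R. Moeckel, Heteroclinic phenomena in the isosceles three-body problem, *SIAM J. Math. Anal.* 15 (1984), 857–876.

[Moe89] R. Moeckel, Chaotic dynamics near triple collision, *Arch. Rational Mech. Anal.* 107 (1989), 37–69.

[Mon] R. Montgomery, Fitting hyperbolic pants to a three-body problem, *Ergodic Theory Dynam. Systems* 25 (2005), 921–947.

[SM] C. L. Siegel, J. K. Moser, *Lectures on Celestial Mechanics*, Springer, 1971.
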